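\documentclass[reqno,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\sA}{\mathsf A}
\newcommand{\st}{\mathrm{st}}
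\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{Brauer diagrams and stable cohomology of the Johnson filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Johnson filtration is a descending series of subgroups of the mapping class group of a surface, beginning with the Torelli group and the Johnson kernel. The stable rational cohomology of the Torelli group is known by work of Kupers--Randal-Williams and Gaifullin. We determine the stable rational cohomology ring of all the other terms, for surfaces with one boundary component. It is the stable cohomology of an ideal in the Torelli Lie algebra, tensored with an exterior algebra on Morita's secondary classes of degrees $5,9,13,\ldots$. In particular these classes are non-trivial, which solves a problem of Morita. We also show that finite index subgroups containing a given term of the filtration have the same stable rational cohomology as the mapping class group.
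\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent Let $\Sigma$ be a compact oriented surface of genus $g$ with one boundary component, $\pi$ its fundamental group and $\Mod$ its mapping class group. Write $\gamma_1G=G$ and $\gamma_{c+1}G=[G,\gamma_cG]$ for the lower central series of a group $G$. The \emph{Johnson filtration}
$$\Mod\supset\cJ_1\supset\cJ_2\supset\cdots$$
is defined by letting $\cJ_c$ be the kernel of the action on $\pi/\gamma_{c+1}\pi$. Its first term is the \emph{Torelli group} $\cI$, with $\Mod/\cI\cong\Sp_{2g}(\bZ)$, and its second term is the \emph{Johnson kernel} $\cK$. We study the rational cohomology of these groups when $g$ is large compared to $c$ and to the degree.

For the Torelli group the answer is known. Put $V:=H_1(\Sigma,\bQ)$ and $U:=\Lambda^3V$, which Johnson \cite{Jo} identified with $H^1(\cI,\bQ)$. Let $R:=\Lambda^*U/\mathsf{IH}$, where $\mathsf{IH}$ is the ideal generated by the elements
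$$\sum_i(v_1\wedge v_2\wedge e_i)\wedge(e_i^\#\wedge v_3\wedge v_4)-(v_3\wedge v_1\wedge e_i)\wedge(e_i^\#\wedge v_2\wedge v_4),$$
for bases $\{e_i\}$ and $\{e_i^\#\}$ of $V$ that are dual under the intersection form. Stably, the invariant subring of $R$ is the polynomial ring on the Miller--Morita--Mumford classes $\kappa_i$. Kupers and Randal-Williams \cite{KRW1} identified the algebraic part of $H^*(\cI,\bQ)$ with $R/(\kappa_1,\kappa_3,\ldots)$ under a finiteness hypothesis. Gaifullin \cite{Ga} recently verified the hypothesis and showed that the algebraic part is everything.

For the later terms, the calculations we know of are in degree one. Dimca and Papadima \cite{DP} proved that the first Betti number of the Johnson kernel of a closed surface of genus at least four is finite. Its first rational homology was then determined in large genus by Dimca--Hain--Papadima \cite{DHP} and Morita--Sakasai--Suzuki \cite{MSS}. The abelianization of $\cJ_c$ is finitely generated in large genus by Ershov--He \cite{EH}, and so is the group itself by Church--Ershov--Putman \cite{CEP}.

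In higher degrees there is a family of candidate classes. The class $\kappa_{2i-1}$ vanishes on $\cK$ for two different reasons: it is pulled back from $\Sp_{2g}(\bZ)$, and it is represented by an invariant element of $\Lambda^{4i-2}U$. By comparing the two, Morita \cite{Mo1} obtained \emph{secondary classes}
$$d_i\in H^{4i-3}(\cK,\bQ),\qquad i\ge1,$$
whose definition we recall in Section \ref{sec:secondary}. The class $d_1$ is the core of the Casson invariant. He posed the following problem.

\begin{problem}[\cite{Mo2}]\label{prob}
Prove that all of the classes $d_2,d_3,\ldots$ are non-trivial.
\end{problem}

We solve this by computing the whole ring. Let $\sA:=R/(\kappa_1)$. We make $\sA\otimes\Sym^*U$ into a differential graded algebra by placing $\Sym^*U$ in degree zero and taking the $\sA$-linear derivation with $1\otimes u\mapsto u\otimes1$.

\begin{thmx}\label{thmA}
In a range $g\gg *$ there is an isomorphism of graded rings
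$$H^*(\cK,\bQ)\cong H^*(\sA\otimes\Sym^*U)\otimes\Lambda^*\{d_2,d_3,\ldots\}.$$
In each degree of this range, both sides are finite dimensional and have the same composition factors as $\Mod$-representations.
\end{thmx}

The secondary classes also survive to any given depth in the filtration.

\begin{corollary}\label{cor:morita}
Let $c,r\ge2$. For all sufficiently large $g$, the product $d_2d_3\cdots d_r$ restricts non-trivially to $\cJ_c$ and to $\gamma_c\cI$. Moreover, each $d_i$ is non-trivial on the Johnson kernel of a closed surface of sufficiently large genus.
\end{corollary}

\subsection{General version of the main theorem}
Let $N$ be either $\cJ_c$ or $\gamma_c\cI$, with $c\ge2$. In both cases $\gamma_c\cI\subseteq N\subseteq\cK$. The \emph{Torelli Lie algebra} is
$$\ft:=\bigoplus_{w\ge1}\ft_w,\qquad\ft_w:=(\gamma_w\cI/\gamma_{w+1}\cI)\otimes\bQ,$$
and we call $w$ the \emph{weight}. The images of the groups $N\cap\gamma_w\cI$ span a graded ideal $\fn\subset\ft$ containing $\ft_{\ge c}$. The cohomology of $\fn$, which we always form one weight at a time, is also graded by weight. We will show that for each $k$ there is a $w_k$ such that $H^k(\fn)$ vanishes in any given weight $w>w_k$ once $g\gg w$. We write $H^k(\fn)^\st$ for the part of weight at most $w_k$.

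\begin{thmx}\label{thmB}
In a range $g\gg *,c$ there is an isomorphism of graded rings
$$H^*(N,\bQ)\cong H^*(\fn)^\st\otimes\Lambda^*\{d_2,d_3,\ldots\}.$$
The classes $d_i$ are $\Mod$-invariant. The group $\Mod$ preserves the increasing filtration by the weight of the first factor, and acts on the associated graded through the natural action of $\Sp_{2g}(\bZ)$ on $H^*(\fn)$. In particular, the multiplicities of the composition factors of $H^k(N,\bQ)$ are eventually independent of $g$.
\end{thmx}

\begin{remark}
For $N=\cJ_c$, the ideal $\fn$ is the sum of $\ft_{\ge c}$ and the kernel of the Johnson homomorphism on $\ft$. That kernel has been studied in a stable range in \cite{KRW2,NW}, but we will not need to know it. We have not made the ranges in Theorems \ref{thmA} and \ref{thmB} explicit.
\end{remark}

We follow the strategy used by Lindell \cite{Li} for the $\mathrm{IA}$-automorphism group of a free group, which builds on \cite{KRW1} and on work of Habiro and Katada \cite{HK}. In that strategy, the cohomology of a kernel is recovered from the cohomology of the ambient group with all algebraic coefficients at once, and the representations which occur are controlled by Brauer diagrams. We apply it to the extension $N\to\cI\to\cI/N$. The classes $d_i$ play the part of the anti-transgression classes in \cite{HK,Li}, and Brauer diagrams provide the bound $w_k$.

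This method only sees those classes on which $\cI$ acts unipotently. Finite dimensionality does not suffice to exclude others, as $\cI/N$ has many representations with finite image. We exclude them by a vanishing theorem for twisted homology, Theorem \ref{thm:vanishing}. It has the following further consequence.

\begin{thmx}\label{thmC}
Let $c\ge1$, let $\Gamma\subseteq\Mod$ be a finite index subgroup containing $\gamma_c\cI$, and let $E$ be an algebraic representation of $\Sp_{2g}(\bZ)$. If $g\ge36c^2(k+1)^2$, then the restriction map
$$H^k(\Mod,E)\to H^k(\Gamma,E)$$
is an isomorphism. In particular, by \cite{MW}, $H^*(\Gamma,\bQ)\cong\bQ[\kappa_1,\kappa_2,\ldots]$ in this range.
\end{thmx}

\begin{remark}
This applies to the level subgroup defined by any finite characteristic quotient of $\pi$ that is nilpotent of class at most $c$. The case of abelian level is a theorem of Putman \cite{Pu2}. The case $k=1$, $E=\bQ$ is proven in \cite{EH,CEP}, with better ranges.
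\end{remark}

\subsection{Overview of the paper}
Section \ref{sec:background} collects the results that we quote. In Section \ref{sec:brauer} we use Brauer diagrams to bound the weights in $H^*(\fn)$. Section \ref{sec:twisted}, which is independent of Section \ref{sec:brauer}, contains the vanishing theorem and the proof of Theorem \ref{thmC}. We combine the two to prove Theorem \ref{thmB} in Section \ref{sec:proofB}, and deduce Theorem \ref{thmA} and Corollary \ref{cor:morita} in Section \ref{sec:ring}.

\subsection{Conventions}
Coefficients are rational when they are omitted, and $g\ge3$ throughout. We write $[m]=\{1,\ldots,m\}$. A \emph{subsurface} is compact, connected and has one boundary component. For a subsurface $Y\subseteq\Sigma$, its Torelli group is $\cI(Y)=\cI\cap\Mod(Y)$. Duals of weight graded spaces are graded duals and are given non-negative weights. We abbreviate ``commutative differential graded algebra'' to cdga.

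\section{Background on the Torelli group}\label{sec:background}

\subsection{Representations of the symplectic group}
A representation of $\Sp_{2g}(\bZ)$ is \emph{algebraic} if it is finite dimensional and extends to the algebraic group $\Sp(V)$. Such representations are semisimple, and each irreducible one is a summand of a tensor power of $V$. We say that an algebraic representation has \emph{degree at most $d$} if it embeds in a sum of tensor powers $V^{\otimes d'}$ with $d'\le d$.

A perfect matching $m$ of a finite set $S$ into ordered pairs, that is, a Brauer diagram, gives an invariant form $\omega_m$ on $V^{\otimes S}$ by applying the intersection form to each pair. The first fundamental theorem of invariant theory states that these forms span all invariant forms. We will use two more facts.

\begin{theorem}[Borel \cite{Bo}; see \cite{LS} for the range]\label{thm:borel}
Let $G\subseteq\Sp_{2g}(\bZ)$ have finite index and let $E$ be algebraic. For $p\le g-2$, restriction $H^p(\Sp_{2g}(\bZ),E)\to H^p(G,E)$ is an isomorphism, and both groups vanish if $p=1$.
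\end{theorem}

Consider sequences $E(g)\to E(g+1)\to\cdots$ of algebraic representations and equivariant maps, such that the image of $E(g)$ in $E(g')$ is fixed by the complementary group $\Sp_{2g'-2g}$. These are the rational $\mathsf{SI}$-modules of \cite{Pa}. Such a module is \emph{finitely generated} if, for some $g_0$, the image of $E(g_0)$ generates the representation $E(g)$ for all $g\ge g_0$. The tensor powers of $V$ are examples.

\begin{theorem}[Patzt \cite{Pa}]\label{thm:patzt}
Subquotients of finitely generated rational $\mathsf{SI}$-modules are finitely generated. The decomposition of a finitely generated module into irreducibles, indexed by partitions, is eventually independent of $g$.
\end{theorem}

\subsection{Stable cohomology of the Torelli group}

\begin{theorem}[Gaifullin \cite{Ga}]\label{thm:gaifullin}
For $k\le g-2$, the representation $H_k(\cI)$ of $\Sp_{2g}(\bZ)$ is algebraic.
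\end{theorem}

This makes the calculation of Kupers and Randal-Williams unconditional.

\begin{theorem}[\cite{KRW1,Ga}; see also \cite{KM}]\label{thm:krw}
In a range $g\gg *$ the following hold.
\begin{enumerate}
\item Morita's extension of the Johnson homomorphism induces an isomorphism from $R^{\Sp(V)}$ to $H^*(\Mod)=\bQ[\kappa_1,\kappa_2,\ldots]$, and $R$ is a free module over this subring.
\item The cup product induces an isomorphism $R/(\kappa_1,\kappa_3,\kappa_5,\ldots)\cong H^*(\cI)$.
\end{enumerate}
\end{theorem}

\subsection{The Torelli Lie algebra}
We identify $\ft_1^\vee$ with $U$. In large genus, $\ft_2^\vee\subset\Lambda^2U$ is the space of relations of $\sA$. Sending all generators of weight at least two to zero therefore defines a cdga map $C^*(\ft)\to\sA$ from the Chevalley--Eilenberg complex. It preserves weights if $\sA^j$ is given weight $j$.

\begin{theorem}[Stable Koszulness \cite{KRW2}; see also \cite{FNW}]\label{thm:koszul}
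For $g\gg w$, the map $C^*(\ft)\to\sA$ is a quasi-isomorphism in weight $w$. In particular $H_q(\ft)_w=0$ for $q\neq w$.
\end{theorem}

Let $\hat\ft$ be the Malcev Lie algebra of $\cI$, and let $\hat\fn$ be the kernel of the map from $\hat\ft$ to the Malcev Lie algebra of $\cI/N$. Hain \cite{Ha1,Ha2} proved that the lower central series of $\hat\ft$ is the weight filtration of a mixed Hodge structure, and that the action on the Malcev Lie algebra of $\pi$ is a morphism of mixed Hodge structures. A functorial splitting of weight filtrations thus gives an isomorphism $\hat\ft\cong\prod_w\ft_w$ which takes $\hat\fn$ to $\prod_w\fn_w$. We fix one. The Malcev Lie algebra of $\cI/N$ is then
$$\fq:=\ft/\fn,$$
which is concentrated in weights $1,\ldots,c-1$ and has $\fq_1=\ft_1$.

\subsection{The integral lower central series}
Let $H:=H_1(\Sigma,\bZ)$, with intersection form $\langle\ ,\ \rangle$. Let $\mathbb B_j$ be the space of $\bZ/2$-valued polynomial functions of degree at most $j$ on the affine space of quadratic refinements of the mod $2$ intersection form. Johnson \cite{Jo} proved that the Johnson and Birman--Craggs--Johnson homomorphisms give an isomorphism
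$$H_1(\cI,\bZ)\cong\Lambda^3H\times_{\Lambda^3(H/2)}\mathbb B_3,$$
which is equivariant and natural for subsurfaces. To keep track of the torsion we put $P:=H\times_{H/2}\mathbb B_1$, as in \cite{MM}. This is an extension of $H$ by the subgroup generated by $\epsilon:=(0,1)$. Every $x\in H$ has a canonical lift $\hat x\in P$, given by evaluating quadratic forms at $x$. Hence a mapping class which fixes $x$ fixes both of its lifts.

\begin{lemma}\label{lem:tensors}
Let $c\ge1$ and $Z:=\gamma_c\cI/\gamma_{c+1}\cI$. There is an equivariant surjection $P^{\otimes3c}\to Z$ with the following property. If $Y$ is a subsurface of genus at least three, then a pure tensor with all entries lying over $H_1(Y,\bZ)$ maps to the class of an element of $\gamma_c\cI(Y)$.
\end{lemma}

\begin{proof}
For $c=1$, send $(x_1,f_1)\otimes(x_2,f_2)\otimes(x_3,f_3)$ to $(x_1\wedge x_2\wedge x_3,f_1f_2f_3)$. The image surjects onto $\Lambda^3H$, and tensors with first entry $\epsilon$ generate the kernel $\mathbb B_2$. For general $c$, compose with the iterated commutator map $H_1(\cI,\bZ)^{\otimes c}\to Z$.
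\end{proof}

In particular, $\ft_w$ is naturally a quotient of $V^{\otimes3w}$.

\section{Brauer diagrams and weights}\label{sec:brauer}

A homology class of $\fn$ which comes from a subsurface is annihilated by the elements of $\ft$ which come from its complement. We turn this observation into a bound on weights. The point is that a tensor with $d$ legs cannot be joined by a Brauer diagram to $d+1$ different tensors.

\begin{lemma}\label{lem:brauer}
Let $V=V_0\oplus V_1$ be an orthogonal decomposition into symplectic subspaces. Let $E$ and $E'$ be algebraic representations, with $E$ of degree at most $d$, and let $\xi\in E$ be fixed by $\Sp(V_1)$. Let
$$\varphi:E\otimes V^{\otimes S_1}\otimes\cdots\otimes V^{\otimes S_{d+1}}\to E'$$
be an equivariant map such that $\varphi(\xi\otimes x_1\otimes\cdots\otimes x_{d+1})=0$ whenever some $x_i$ lies in $V_1^{\otimes S_i}$. If $\dim V_1\ge d+2\sum|S_i|$, then $\varphi(\xi\otimes-)=0$.
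\end{lemma}

\begin{proof}
The image of $\varphi$ has degree at most $d+\sum|S_i|$, so we may assume that $E'=V^{\otimes r}$ with $r\le d+\sum|S_i|$. By duality we regard $\varphi$ as an invariant form on $E\otimes V^{\otimes S}$, where $S=S_1\sqcup\cdots\sqcup S_{d+1}\sqcup[r]$. Note that $|S|\le\dim V_1$. By semisimplicity we may also assume that $E$ is a sum of tensor powers $V^{\otimes d'}$ with $d'\le d$.

The first fundamental theorem for $\Sp(V_1)$ shows that $\xi$ is a sum of tensors built from vectors of $V_0$ and copies of the invariant bivector of $V_1$. That bivector is the difference of those of $V$ and $V_0$, so we may use the bivector of $V$ in its place. Since $\varphi$ is a linear combination of Brauer diagrams, we obtain
$$\varphi(\xi\otimes-)=\sum_{(A,m)}\theta_{A,m}\otimes\omega_m.$$
Here $A\subseteq S$ has at most $d$ elements, $m$ is a perfect matching of $S\setminus A$ with its pairs ordered in some fixed way, and $\theta_{A,m}$ is a form on $V^{\otimes A}$ which factors through the projection to $V_0^{\otimes A}$.

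Suppose that some $\theta_{A,m}$ is non-zero, and take $|A|$ minimal. Form a pure tensor $x\in V^{\otimes S}$ by placing in the positions $A$ vectors of $V_0$ on which $\theta_{A,m}$ is non-zero, and placing on the pairs of $m$ distinct hyperbolic pairs from a symplectic basis of $V_1$. If the term $(A',m')$ is non-zero on $x$, then $A'\subseteq A$. Minimality gives $A'=A$, and then $m'=m$. Thus $\varphi(\xi\otimes x)\neq0$. But $A$ is disjoint from some $S_i$, which contradicts the hypothesis.
\end{proof}

\begin{proposition}\label{prop:gap}
There are integers $w_0\le w_1\le\cdots$, depending only on $c$, such that for every $w>w_q$ we have $H_q(\fn)_w=0$ for all sufficiently large $g$.
\end{proposition}

\begin{proof}
We take $w_0=0$ and use induction on $q$. Put
$$v:=w_{q-1}+c(q+1),\qquad d:=3v,\qquad w_q:=v+cd.$$
Fix $w>w_q$. Only weights at most $w$ matter in what follows, and we take $g$ large compared to $w$. Let $M:=H_q(\fn)$, which is a graded $\fq$-module, and let $M':=M_{\le v}$.

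Consider the Hochschild--Serre spectral sequence $E^2_{p,j}=H_p(\fq,H_j(\fn))\Rightarrow H_{p+j}(\ft)$. In the weights belonging to $(v,w]$, the group $H_q(\ft)$ vanishes by Theorem \ref{thm:koszul}, and the terms with $p+j=q+1$ and $j<q$ vanish by induction. So $E^2_{0,q}=M/\fq M$ vanishes in these weights, and $M'$ generates $M$ in weights at most $w$.

Let $F_e\subseteq M$ be spanned by the elements $x_1\cdots x_j\xi$ with $j\le e$, $x_i\in\fq$ and $\xi\in M'$. The action induces an equivariant surjection
\begin{equation}\label{eq:symbol}
M'\otimes\fq^{\otimes(d+1)}\to F_{d+1}/F_d,
\end{equation}
which is symmetric in the factors $\fq$. We claim that it is zero.

The Chevalley--Eilenberg complex exhibits $M'$ as a subquotient of a finite sum of tensor powers $V^{\otimes3j}$ with $j\le v$, naturally in $g$. Therefore $M'$ has degree at most $d$. By Theorem \ref{thm:patzt} it is generated, as a representation, by the classes $\xi$ coming from a subsurface $Y$ whose genus is independent of $g$. Let $V_0=H_1(Y)$ and $V_1=V_0^\perp$, so that $\xi$ is fixed by $\Sp(V_1)$. An element of $\ft_j$ in the image of $V_1^{\otimes3j}$ comes from a subsurface disjoint from $Y$. It commutes with the image of the Torelli Lie algebra of $Y$, and so annihilates $\xi$. By symmetry, \eqref{eq:symbol} vanishes on $\xi\otimes x_1\otimes\cdots\otimes x_{d+1}$ whenever any one of the $x_i$ is such an element. We precompose with the surjections $V^{\otimes3j}\to\fq_j$ and apply Lemma \ref{lem:brauer} to get the claim.

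Thus $F_{d+1}=F_d$, so $F_d$ is the submodule generated by $M'$. It lies in weights at most $v+cd<w$, whence $M_w=0$.
\end{proof}

\section{Stable homology with twisted coefficients}\label{sec:twisted}

In this section we fix $c\ge1$ and write $n:=3c$ and $Z:=\gamma_c\cI/\gamma_{c+1}\cI$. By Lemma \ref{lem:tensors}, a character $\chi:Z\to\bC^\times$ can be evaluated both on $\gamma_c\cI$ and on $P^{\otimes n}$.

\begin{definition}
An $\cI$-module $W$ has \emph{type $\chi$} if $z-1$ acts invertibly on $W$ for every $z\in\gamma_c\cI$ with $\chi(z)\neq1$.
\end{definition}

\begin{theorem}\label{thm:vanishing}
If $W$ has type $\chi\neq1$ and $g\ge4n^2(k+1)^2$, then $H_k(\cI,W)=0$.
\end{theorem}

We will show that the homology is generated by classes from subsurfaces with large complement, and that all such classes vanish. For the second step we use elements on which $\chi$ is non-trivial and which commute with large subgroups, as was done in degree one in \cite{EH,CEP}. The difficulty is that $\chi$ may be trivial on the complement of the given subsurface. We get around it by dragging handles from the complement through the subsurface, in the spirit of the handle moves of \cite{GRW,Pu1}.

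\subsection{Cubes of groups}
A \emph{cube of groups} is a functor $S\mapsto G_S$ from the poset of subsets of $[m]$ to groups. A module over it is a functor $S\mapsto M_S$ to abelian groups, with compatible actions of the groups $G_S$. For $T\subseteq[m]$, let $\mathbf F_T$ be the module whose value at $S$ is $\bZ[G_S]$ if $T\subseteq S$ and zero otherwise. It represents the functor $M\mapsto M_T$, so it is projective.

\begin{definition}
A cube of groups is \emph{small} if the constant module $\bZ$ has a resolution whose term in degree $q$ is a direct sum of modules $\mathbf F_T$ with $|T|\le2q$.
\end{definition}

\begin{lemma}\label{lem:small}
The following cubes are small.
\begin{enumerate}
\item Constant cubes.
\item The cube in which $G_S$ is free on $\{x\in X\mid T_x\subseteq S\}$, for a set $X$ and subsets $T_x\subseteq[m]$ with $|T_x|\le2$.
\item Any extension $1\to A_S\to G_S\to\bar G_S\to1$ of small cubes.
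\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use any free resolution, with $T=\varnothing$ throughout. For (2), use the standard resolution $0\to\bigoplus_x\mathbf F_{T_x}\to\mathbf F_\varnothing\to\bZ\to0$.

For (3), regard the resolution for $\bar G$ as a complex of $G$-modules. A summand $\bar{\mathbf F}_T$ in degree $p$ takes the value $\bZ[G_S]\otimes_{A_S}\bZ$ at $S\supseteq T$. We resolve it by inducing the resolution for $A$ up to $G$, and replacing the values at $S\not\supseteq T$ by zero. In degree $q$ this is a sum of modules $\mathbf F_{T\cup T'}$ with $|T\cup T'|\le2p+2q$. Wall's construction \cite{Wa}, which only uses projectivity, assembles these into a resolution of $\bZ$ in which such a summand has degree $p+q$.
\end{proof}

\begin{lemma}\label{lem:commuting}
Let $G_\bullet$ be a small cube, $G_{[m]}\to\Gamma$ a homomorphism and $W$ a $\Gamma$-module. Suppose that $[m]$ is partitioned into $l=2k+1$ blocks, and that $z_1,\ldots,z_l\in\Gamma$ are commuting elements such that
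\begin{enumerate}
\item $z_i$ centralizes the image of $G_S$ whenever $S$ is disjoint from the $i$th block,
\item $z_i-1$ acts invertibly on $W$.
\end{enumerate}
Then the map $H_k(G_{[m]},W)\to H_k(\Gamma,W)$ is zero.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the poset of proper subsets $A\subsetneq[l]$, and let $S(A)$ be the union of the blocks indexed by $A$. We first claim that
\begin{equation}\label{eq:hocolim}
\hocolim_{A\in\mathcal D}C_*(G_{S(A)},W)\to C_*(G_{[m]},W)
\end{equation}
is surjective on $H_k$. We may compute this diagram with a resolution as in the definition of smallness. Each summand $\mathbf F_T$ contributes the diagram which is $W$ when $S(A)\supseteq T$ and zero otherwise. The set of such $A$ is either empty or has a least element. Hence the homotopy colimit is quasi-isomorphic to the colimit, which is the subcomplex of the target spanned by the summands for which $T$ misses some block. As $2k<l$, this subcomplex contains everything of degree at most $k$. This proves the claim.

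Now let $\mathcal E$ be the poset of pairs $A\subseteq B\subsetneq[l]$, where $(A,B)\le(A',B')$ if $A\subseteq A'$ and $B\supseteq B'$. The projection $\mathcal E\to\mathcal D$ to the first entry is homotopy final. Indeed, the poset of pairs with $A\supseteq A_0$ is contracted by $(A,B)\ge(A_0,B)\le(A_0,A_0)$. So we may index the homotopy colimit in \eqref{eq:hocolim} by $\mathcal E$ instead.

Let $\Gamma_{A,B}\subseteq\Gamma$ be generated by the image of $G_{S(A)}$ and the $z_i$ with $i\notin B$. These subgroups increase with $(A,B)$, so the composite of \eqref{eq:hocolim} with the map to $C_*(\Gamma,W)$ factors through $\hocolim_{\mathcal E}C_*(\Gamma_{A,B},W)$. For $i\notin B$ the element $z_i$ is central in $\Gamma_{A,B}$. Thus $z_i-1$ acts on $H_*(\Gamma_{A,B},W)$ both invertibly and by zero, and this last homotopy colimit is acyclic.
\end{proof}

\subsection{Surfaces with holes}\label{sec:holes}
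Suppose that $\Sigma$ is obtained from a subsurface $Y$ by gluing disjoint subsurfaces $\Sigma_1,\ldots,\Sigma_l$ to it along boundary arcs. We view each $\Sigma_i$ as a disc with some pairs of interlaced bands attached. We call such a pair a \emph{handle}. The handle $s$ carries homology classes $a_s,b_s$ with $\langle a_s,b_s\rangle=1$.

Choose some of these handles, call them \emph{moving}, and index them by $[m]$. The remaining handles are called \emph{fixed}. For $s\in[m]$, extend the band carrying $a_s$ inside its $\Sigma_i$ until its two ends are attached to $Y$, next to each other. For $S\subseteq[m]$, let $Y_S$ be the union of $Y$ and the bands indexed by $S$. This is a copy of $Y$ with $|S|$ holes, whose boundary curves represent the classes $a_s$, $s\in S$. If $S$ contains no handle of $\Sigma_i$, then $Y_S$ is disjoint from the interior of $\Sigma_i$.

Let $L\subset H$ be spanned by $a_1,\ldots,a_m$, and put
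$$\Gamma_L:=\{f\in\Mod\mid(f-1)H\subseteq L\}.$$
This group contains $\cI$. It acts trivially on $L^\perp$, since it preserves the intersection form. Let $G_S\subseteq\Mod(Y_S)$ be the preimage of $\Gamma_L$. As $\Mod(Y_S)$ preserves $L$, this is a normal subgroup. Note that $G_\varnothing=\cI(Y)$.

For $s\in S$, capping the hole $s$ with a disc gives a retraction $\Mod(Y_S)\to\Mod(Y_{S\setminus s})$. By the Birman exact sequence, its kernel is the fundamental group of the unit tangent bundle of the capped surface. It is thus a central extension of
$$\pi_1(Y_{S\setminus s})=\pi_1(Y)*\langle x_{s'}\mid s'\in S\setminus s\rangle$$
by the infinite cyclic group generated by the twist about the hole $s$. Here $x_{s'}$ is a loop around the hole $s'$. Up to an overall choice of sign, pushing the hole $s$ along a loop whose class is $u\in H_1(Y,\bZ)$ modulo $L$ acts on $H/L$ by
\begin{equation}\label{eq:push}
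x\mapsto x+\langle a_s,x\rangle u.
\end{equation}
Indeed, for a simple loop the push is a product of opposite twists about two curves whose classes differ by $a_s$, together with a power of the twist about the hole. The general case follows because simple loops generate.

\begin{lemma}\label{lem:holes}
The cube $S\mapsto G_S$ is small.
\end{lemma}

\begin{proof}
Write an element of $G_S$ as a push of the hole $s$ times an element of $\Mod(Y_{S\setminus s})$. The second factor fixes $b_s$. Evaluating \eqref{eq:push} on $b_s$ shows that $u=0$ for the first factor, so both factors lie in $G_S$. Capping therefore restricts to a surjection $G_S\to G_{S\setminus s}$. Its kernel is a central extension by $\bZ$ of the kernel of $\pi_1(Y_{S\setminus s})\to H_1(Y,\bZ)$.

The latter kernel is free. A basis is given by a basis of $\gamma_2\pi_1(Y)$ together with the elements $\tau x_{s'}\tau^{-1}$, where $s'\in S\setminus s$ and $\tau$ runs over fixed coset representatives of $\gamma_2\pi_1(Y)$ in $\pi_1(Y)$. All of this is natural in $S$.

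Now cap the holes $m,m-1,\ldots,1$ in turn. We get a tower of cubes $S\mapsto G_{S\cap[s]}$, which ends with the constant cube $\cI(Y)$. The kernel at the stage $s$ is an extension of two cubes as in Lemma \ref{lem:small}(2), whose basis elements have $T_x=\{s\}$ or $T_x=\{s,s'\}$. The result follows from Lemma \ref{lem:small}.
\end{proof}

\subsection{The vanishing theorem}

\begin{proposition}\label{prop:kill}
Let $W$ have type $\chi\neq1$ and let $\Sigma'\subset\Sigma$ be a subsurface of genus at most $g-2n(n+1)(2k+1)$. Then the map $H_k(\cI(\Sigma'),W)\to H_k(\cI,W)$ is zero.
\end{proposition}

\begin{proof}
Put $l:=2k+1$. We write $\Sigma$ as the boundary connected sum of $\Sigma'$ with a set $I$ of handles, so $|I|\ge2nl(n+1)$. Extend their classes $a_s,b_s$ to a symplectic basis of $H$. By a \emph{letter} we mean either $\epsilon$ or the canonical lift of a basis vector, and by a \emph{word} we mean a tensor product of $n$ letters. Words generate $P^{\otimes n}$, so $\chi$ is non-trivial on some word.

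\emph{Step 1: choosing handles.} For $J\subseteq I$, let $P_J\subset P$ be the preimage of the span of the handles in $J$. Let $j(J)\in\{0,\ldots,n\}$ be the largest number of entries from $P_J$ in a word on which $\chi$ is non-trivial. By multilinearity,
\begin{equation}\label{eq:maximal}
\chi\text{ is trivial on every pure tensor with more than }j(J)\text{ entries in }P_J.
\end{equation}
Choose $J$ to maximize $|J|-2nl\cdot j(J)$, and put $j:=j(J)$. Comparing with $I$ gives $|J|\ge2nl$. Comparing with a subset $J'\subseteq J$ shows that $j(J')=j$ whenever $|J\setminus J'|<2nl$.

We now choose disjoint sets $J_1,\ldots,J_l\subseteq J$ of size $2n$, one after another. Given the first $i-1$ of them, let $J'$ be their complement in $J$, and choose a word $\mathbf x_i$ with $\chi(\mathbf x_i)\neq1$ which has $j$ entries in $P_{J'}$. By \eqref{eq:maximal}, its other entries are not in $P_J$. Let $J_i\subseteq J'$ consist of $n$ fixed handles, which include all handles of $J$ occurring in $\mathbf x_i$, and $n$ further moving handles.

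Any permutation of the pairs $(a_s,b_s)$, $s\in I$, is realized by a mapping class supported outside $\Sigma'$. So there is a decomposition as in Section \ref{sec:holes} in which $\Sigma'\subseteq Y$ and $\Sigma_i$ has the handles $J_i$. The entries of $\mathbf x_i$ outside $P_J$ lie over $H_1(Y,\bZ)$. The moving handles of $\Sigma_i$ form the $i$th block of $[m]$.

\emph{Step 2: constructing commuting elements.} Assign to the entries of $\mathbf x_i$ outside $P_J$ distinct moving handles of $\Sigma_i$, and write $\hat u_s$ for the entry assigned to $s$. Let $\mathbf y_i$ be obtained from $\mathbf x_i$ by replacing each such entry $\hat u_s$ with $\hat b_s$. All entries of $\mathbf y_i$ lie over $H_1(\Sigma_i,\bZ)$, so by Lemma \ref{lem:tensors} it is represented by some $y_i\in\gamma_c\cI(\Sigma_i)$. The $y_i$ commute with each other, and $y_i$ centralizes the image of $G_S$ if $S$ misses the $i$th block.

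By \eqref{eq:push}, there is a product of pushes $\psi\in\Mod(Y_{[m]})$ such that $\psi(b_s)\equiv b_s+u_s$ modulo $L$ for each assigned handle $s$. Put $z_i:=\psi y_i\psi^{-1}$, and let $f\in\Gamma_L$. The mapping class $f\psi$ fixes $\epsilon$ and the letters of the fixed handles. For each assigned $s$, it sends $\hat b_s$ to the sum of $\hat u_s$ and an element of $P_J$. Hence $f\psi(\mathbf y_i)$ is the sum of $\mathbf x_i$ and pure tensors with more than $j$ entries in $P_J$. By \eqref{eq:maximal},
\begin{equation}\label{eq:active}
\chi(fz_if^{-1})=\chi(\mathbf x_i)\neq1\qquad\text{for all }f\in\Gamma_L.
\end{equation}

\emph{Step 3: conclusion.} Let $W':=\bZ[\Gamma_L]\otimes_{\cI}W$. By \eqref{eq:active}, each $z_i-1$ acts invertibly on $W'$. The cube $\psi G_\bullet\psi^{-1}$ is small by Lemma \ref{lem:holes}, and its value at $[m]$ is $G_{[m]}$ by normality. Lemma \ref{lem:commuting}, applied to this cube, shows that the second map in
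$$H_k(\cI(\Sigma'),W)\to H_k(G_{[m]},W')\to H_k(\Gamma_L,W')\cong H_k(\cI,W)$$
is zero. The isomorphism is Shapiro's lemma, and the composite is the map in the statement.
\end{proof}

To generate the homology from subsurfaces, we use a connectivity theorem of Putman. A \emph{tethered handle} is an orientation preserving embedding in $\Sigma$ of a torus with one boundary component, together with an arc joining its boundary to a fixed interval in $\partial\Sigma$. For a homomorphism $\mu:H\to\bZ^n$, let $X_\mu$ be the simplicial complex whose vertices are the isotopy classes of tethered handles on whose homology $\mu$ vanishes, and whose simplices are the collections that can be realized disjointly. We only need the following weak form of his bound.

\begin{theorem}[Putman \cite{Pu1}]\label{thm:putman}
If $g\ge4(n+1)(k+1)$, then $X_\mu$ is $k$-connected.
\end{theorem}

The group $\cI$ acts on $X_\mu$. The tethers order the vertices of each simplex, and the stabilizer of a $p$-simplex $\sigma$ is $\cI(\Sigma_\sigma)$. Here $\Sigma_\sigma$ is the complementary subsurface, which has genus $g-p-1$.

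\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
For $k=0$ the statement is immediate, so let $k\ge1$ and use induction. Put $h:=2n(n+1)(2k+1)$. As $n\ge3$, we have $g-h\ge4n^2k^2+n^2(2k+1)$. Thus every $g'\ge g-h$ satisfies
$$g'-k-1\ge4n^2k^2\qquad\text{and}\qquad g'\ge4(n+1)(k+1).$$

Let $\Sigma'$ be a subsurface of such a genus $g'$ for which $\chi$ is non-trivial on $\gamma_c\cI(\Sigma')$. Choose a pure tensor on which $\chi$ is non-trivial, with entries over $x_1,\ldots,x_n\in H_1(\Sigma',\bZ)$. Form the complex $X_\mu$ of $\Sigma'$ for $\mu=(\langle x_i,-\rangle)_i$. For every simplex $\sigma$, the classes $x_i$ lie in $H_1(\Sigma'_\sigma,\bZ)$. So for simplices of dimension at most $k$, the character $\chi$ remains non-trivial on $\gamma_c\cI(\Sigma'_\sigma)$. The spectral sequence
$$E^1_{p,q}=\bigoplus_{\text{orbits of $p$-simplices }\sigma}H_q(\cI(\Sigma'_\sigma),W)$$
converges to $H_{p+q}(\cI(\Sigma'),W)$ for $p+q\le k$ by Theorem \ref{thm:putman}. By induction, $E^1_{p,q}=0$ for $q<k$ and $p\le k$. Hence $H_k(\cI(\Sigma'),W)$ is generated by classes from subsurfaces of genus $g'-1$ on which $\chi$ is still non-trivial.

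Starting from $\Sigma$ and repeating this $h$ times, we find that $H_k(\cI,W)$ is generated by classes from subsurfaces of genus $g-h$. These vanish by Proposition \ref{prop:kill}.
\end{proof}

\subsection{Unipotence}
We call a rational representation of $\Mod$ \emph{relatively unipotent} if it has a finite filtration whose quotients are algebraic representations of $\Sp_{2g}(\bZ)$. This class is closed under subquotients, extensions, duals and tensor products.

\begin{proposition}\label{prop:unipotent}
Let $N$ be a normal subgroup of $\Mod$ with $\gamma_c\cI\subseteq N\subseteq\cI$. If $g\ge36c^2(k+1)^2$, then $H_k(N)$ is relatively unipotent.
\end{proposition}

\begin{proof}
We begin with an observation. Let $A$ be an invariant subgroup of some $\gamma_j\cI/\gamma_{j+1}\cI$, and let $E$ be a relatively unipotent representation of $\Mod/\gamma_{j+1}\cI$. Then $H_p(A,E)$ is relatively unipotent. Indeed, by long exact sequences we may assume that $E$ is algebraic, and then $H_p(A,E)=\Lambda^p(A\otimes\bQ)\otimes E$. Similarly, filtering $N/\gamma_c\cI$ by the lower central series of $\cI$ shows that its homology with relatively unipotent coefficients is relatively unipotent. By the Hochschild--Serre spectral sequence, it therefore suffices to treat the terms of the lower central series.

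The first term is covered by Theorem \ref{thm:gaifullin}. Suppose that $g\ge36c^2(k+1)^2$ and that $H_j(\gamma_c\cI)$ is relatively unipotent for $j\le k$. We prove the same for $N=\gamma_{c+1}\cI$. By induction on the degree, we may assume it for $H_j(N)$ with $j<k$. Let $M:=H_k(N)=H_k(\cI,\bQ[\cI/N])$. The ring $\bQ[Z]$ is noetherian and central in $\bQ[\cI/N]$. Let $\mathfrak a$ be its augmentation ideal.

A maximal ideal $\mathfrak p\neq\mathfrak a$ of $\bQ[Z]$ has a number field as its residue field, and so defines a character $\chi\neq1$. The localization $\bQ[\cI/N]_{\mathfrak p}$ has type $\chi$. By Theorem \ref{thm:vanishing} and exactness of localization, $M_{\mathfrak p}=0$. Consequently every element of $M$ is annihilated by a power of $\mathfrak a$.

Next, a standard argument shows that $M$ is finitely generated over $\bQ[Q]$, where $Q:=\Mod/N$. The groups $\Mod$ and $Q$ are of type $\mathrm{FP}_\infty$, the latter because it is an extension of $\Sp_{2g}(\bZ)$ by a finitely generated nilpotent group. So $H_*(N)$ is the homology of a complex of finitely generated free $\bQ[Q]$-modules. Its homology in degrees below $k$ is finite dimensional, hence of type $\mathrm{FP}_\infty$. Kernels of surjections between modules of type $\mathrm{FP}_\infty$ are of this type. Working upwards from degree zero, we find that the $k$-cycles are finitely generated.

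As $\mathfrak a$ is $Q$-invariant, it follows that $\mathfrak a^eM=0$ for some $e$. In the spectral sequence $E^2_{p,j}=H_p(Z,H_j(N))\Rightarrow H_{p+j}(\gamma_c\cI)$, the abutment in degree $k$ and all rows $j<k$ are relatively unipotent. Therefore so is $E^2_{0,k}=M/\mathfrak aM$. Finally, $\mathfrak a^iM/\mathfrak a^{i+1}M$ is a quotient of $(Z\otimes\bQ)^{\otimes i}\otimes M/\mathfrak aM$, so $M$ is relatively unipotent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Write the permutation representation $\bQ[\Mod/\Gamma]$ as $\bQ\oplus F$. By Shapiro's lemma we must show that $H^k(\Mod,E\otimes F)=0$. Let $Q:=\Mod/\gamma_c\cI$. By Proposition \ref{prop:unipotent} and the Hochschild--Serre spectral sequence, it is enough to show that $H^p(Q,E'\otimes F)=0$ for $p\le k$ and all algebraic $E'$. Equivalently, $H^p(Q,E')\to H^p(Q',E')$ should be an isomorphism, where $Q':=\Gamma/\gamma_c\cI$.

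Let $\Delta:=\cI/\gamma_c\cI$. This nilpotent group has the same rational cohomology as its finite index subgroup $\Delta\cap Q'$. That cohomology is an iterated extension of algebraic representations of $\Sp_{2g}(\bZ)$, and the extensions split by Theorem \ref{thm:borel}. The same theorem now shows that the Hochschild--Serre spectral sequences for $\Delta\subset Q$ and $\Delta\cap Q'\subset Q'$ agree on the second page in total degrees at most $g-2$. Their abutments therefore agree in degrees at most $g-3$, which suffices.
\end{proof}

\section{Proof of Theorem B}\label{sec:proofB}

From now on $N$ is again $\cJ_c$ or $\gamma_c\cI$, with $c\ge2$.

\subsection{The secondary classes}\label{sec:secondary}
Choose an invariant element $\beta_i\in\Lambda^{4i-2}U$ whose image in $R$ is $\kappa_{2i-1}$. Our results hold for every such choice. Since $\Lambda^*U=H^*(\cI/\cK)$, the element $\beta_i$ pulls back to a relative class in $H^{4i-2}(\cI,\cK)$. Consider the exact sequence
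$$H^{4i-3}(\cI)\to H^{4i-3}(\cK)\to H^{4i-2}(\cI,\cK)\to H^{4i-2}(\cI).$$
For $g\gg i$, Theorem \ref{thm:krw} shows that the first map is zero and that the last map annihilates our relative class. We define $d_i$ to be its unique preimage in $H^{4i-3}(\cK)$. It is $\Mod$-invariant by uniqueness. In terms of cochains, $d_i$ is the restriction to $\cK$ of any primitive of the cocycle $\beta_i$ on $\cI$. We use the same symbol for its restriction to $N$.

\subsection{Coefficients in the regular representation}
Let $\cO$ be the ring of polynomial functions on the unipotent group $\exp\fq$. It is graded by weight and has two commuting actions of $\fq$, both of which lower weights. For either action we have $H^*(\fq,\cO)=\bQ$. If $\cM$ is a non-negatively graded cdga with a map $C^*(\fq)\to\cM$, we use one of the actions to form
$$\cM(\cO):=\cM\otimes_{C^*(\fq)}C^*(\fq,\cO).$$
Its underlying graded algebra is $\cM\otimes\cO$. The other action makes it a complex of locally nilpotent $\fq$-modules. Filtering by the degree in $\cM$ shows that the inclusion of invariants
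\begin{equation}\label{eq:invariants}
\cM\to C^*(\fq,\cM(\cO))
\end{equation}
is a quasi-isomorphism.

For a group $G$, let $\Omega(G)$ be Sullivan's cdga of polynomial forms on its nerve. For a finite dimensional nilpotent Lie algebra $\mathfrak l$ there is a natural cdga map $C^*(\mathfrak l)\to\Omega(\exp\mathfrak l)$; see \cite{Su,Ge}. Applying this to the nilpotent quotients of $\hat\ft$ gives a map $C^*(\ft)\to\Omega(\cI)$. Its composite with restriction to $N$ factors through $C^*(\fn)$.

\begin{lemma}\label{lem:recover}
Restriction to $N$ and evaluation at the identity of $\exp\fq$ define a cdga map $\Omega(\cI)(\cO)\to\Omega(N)$. It is an isomorphism on $H^k$ if $g\ge36c^2(k+1)^2$.
\end{lemma}

\begin{proof}
By the de Rham theorem with local coefficients, the cohomology of the source is $\varinjlim_wH^*(\cI,\cO_{\le w})$. The group $\Delta:=\cI/N$ is finitely generated and nilpotent, so its cohomology commutes with direct limits. We obtain a spectral sequence with $E_2^{p,j}=H^p(\Delta,H^j(N)\otimes\cO)$.

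For $j\le k$, Proposition \ref{prop:unipotent} shows that $H^j(N)$ is a finite dimensional unipotent representation of $\Delta$, and hence an algebraic representation of $\exp\fq$. Its tensor product with $\cO$ is thus a sum of copies of $\cO$, and evaluation at the identity identifies the invariants with $H^j(N)$. By Nomizu's theorem \cite{No}, extended to unipotent coefficients by the five lemma, $H^*(\Delta,\cO)=H^*(\fq,\cO)=\bQ$. So the rows $j\le k$ are concentrated in the column $p=0$, and the edge map is an isomorphism.
\end{proof}

Theorem \ref{thm:koszul} only controls weights which are small compared to $g$. The next lemma shows that a sufficiently long gap in the weights allows us to discard all the others.

\begin{lemma}\label{lem:compare}
Let $C^*(\fq)\to\cM\to\cN$ be cdga maps, where $\cM$ has a non-negative weight grading which the first map respects. Let $w\ge v+c(k+1)$, and suppose that for all $j\le k+1$
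\begin{enumerate}
\item $H^j(\cM(\cO))$ vanishes in the weights belonging to $(v,w]$,
\item $H^j(\cM)_{\le w}\to H^j(\cN)$ is an isomorphism.
\end{enumerate}
Then $H^j(\cM(\cO))_{\le w}\to H^j(\cN(\cO))$ is an isomorphism for $j\le k$.
\end{lemma}

\begin{proof}
The subcomplex $\mathcal F:=\cM(\cO)_{\le w}$ is preserved by $\fq$. In weights at most $w$, the complex $C^*(\fq,\mathcal F)$ coincides with $C^*(\fq,\cM(\cO))$, so it is quasi-isomorphic to $\cM$ by \eqref{eq:invariants}. In weights greater than $w$ it has no cohomology in degrees at most $k+1$. Indeed, by (1) the space $C^p(\fq)\otimes H^j(\mathcal F)$ has weights at most $cp+v\le w$ when $p+j\le k+1$. Together with (2) and \eqref{eq:invariants}, this shows that $C^*(\fq,\mathcal F)\to C^*(\fq,\cN(\cO))$ is an isomorphism on cohomology in degrees at most $k+1$.

Let $\mathcal C$ be the cone of $\mathcal F\to\cN(\cO)$. Then $C^*(\fq,\mathcal C)$ is acyclic in degrees at most $k$. If $j$ is minimal with $H^j(\mathcal C)\neq0$, then $H^j(C^*(\fq,\mathcal C))=H^j(\mathcal C)^{\fq}$, which is non-zero by local nilpotence. Hence $j>k$, and the lemma follows.
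\end{proof}

\subsection{A model for the Torelli group}

\begin{proof}[Proof of Theorem \ref{thmB}]
Fix $k$. For each $i\ge2$ with $4i-3\le k$, introduce a generator $\delta_i$ of degree $4i-3$ and weight $4i-2$. Define
$$\cM:=C^*(\ft)\otimes\Lambda^*\{\delta_i\},\qquad\partial\delta_i:=\beta_i\in\Lambda^{4i-2}\ft_1^\vee.$$
For large $g$, the image of $\beta_i$ in $\Omega(\cI)$ is exact. By choosing primitives we extend $C^*(\ft)\to\Omega(\cI)$ to a map $\cM\to\Omega(\cI)$. We check the hypotheses of Lemma \ref{lem:compare} for this map.

Since $\fn$ has no elements of weight one, $\beta_i$ restricts to zero in $C^*(\fn)$. Restriction and evaluation at the identity thus give a commutative square of cdgas
$$\begin{array}{ccc}
\cM(\cO)&\longrightarrow&\Omega(\cI)(\cO)\\
\downarrow&&\downarrow\\
C^*(\fn)\otimes\Lambda^*\{\delta_i\}&\longrightarrow&\Omega(N).
\end{array}$$
In the lower left corner $\delta_i$ is a cocycle, and its image in $\Omega(N)$ represents $d_i$. The left vertical map is a weight preserving quasi-isomorphism. To see this, filter by the number of factors $\delta_i$ and use Shapiro's lemma $H^*(\ft,\cO)\cong H^*(\fn)$. By Proposition \ref{prop:gap}, there is therefore a $v\ge0$, depending only on $k$ and $c$, such that hypothesis (1) holds for any given $w$ once $g$ is large. We take $v$ at least as large as the sum of $w_{k+1}$ and the weights of all the $\delta_i$, and fix $w\ge v+c(k+1)$.

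By Theorem \ref{thm:koszul}, for large $g$ the cdga $\cM$ is quasi-isomorphic in weights at most $w$ to the Koszul complex of $\sA$ on those $\kappa_{2i-1}$ with $i\ge2$ and $4i-2\le k+1$. By Theorem \ref{thm:krw}(1), these form a regular sequence in such weights. So $H^*(\cM)$ agrees there with the quotient of $\sA$ by these classes, in which weight equals degree. Theorem \ref{thm:krw}(2) now gives hypothesis (2).

Lemmas \ref{lem:compare} and \ref{lem:recover} show that the ring homomorphism induced by the bottom of the square restricts to an isomorphism
$$H^*(\fn)^\st\otimes\Lambda^*\{d_2,d_3,\ldots\}\to H^*(N)$$
in degrees at most $k$. For large $g$ its source is closed under products in these degrees, again by Proposition \ref{prop:gap}.

It remains to describe the action. The map $H^*(\fn)\to H^*(N)$ is the natural map from the continuous cohomology of $\hat\fn$, so it is $\Mod$-equivariant. The group $\Mod$ preserves the lower central series of $\hat\ft$ and acts on its quotients through $\Sp_{2g}(\bZ)$. This gives the statement about the filtration. Finally, $H_j(\fn)_{\le w_j}$ is a subquotient of a finite sum of tensor powers of $V$, so its multiplicities stabilize by Theorem \ref{thm:patzt}.
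\end{proof}

\section{The cohomology ring of the Johnson kernel}\label{sec:ring}

The ring $H^*(\fn)^\st$ can be computed from an explicit complex, without any truncation of the weights.

\begin{proposition}\label{prop:explicit}
In a range $g\gg *,c$ there is a weight preserving, $\Sp(V)$-equivariant ring isomorphism $H^*(\fn)^\st\cong H^*(\sA(\cO))$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{lem:compare} to the equivariant map $C^*(\ft)\to\sA$. The cohomology of $C^*(\ft)(\cO)$ is $H^*(\fn)$, so hypothesis (1) is Proposition \ref{prop:gap}. Hypothesis (2) is Theorem \ref{thm:koszul}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
For $N=\cK$, the Lie algebra $\fq=\ft_1$ is abelian and $\cO=\Sym^*U$. Then $\sA(\cO)$ is the cdga $\sA\otimes\Sym^*U$ from the introduction. The result follows from Theorem \ref{thmB} and Proposition \ref{prop:explicit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:morita}]
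The first statement is contained in Theorem \ref{thmB}. For a closed surface, Morita \cite{Mo1} represents $\kappa_{2i-1}$ by two cocycles on the mapping class group. One is pulled back from $\Sp_{2g}(\bZ)$, and the other is obtained from an invariant in $\Lambda^{4i-2}(U/V)^\vee$ by means of the extended Johnson homomorphism. His class is the restriction to the Johnson kernel of a primitive of their difference.

Pull these cochains back to $\cI$ by capping $\partial\Sigma$ with a disc. The first cocycle becomes zero. By Theorem \ref{thm:krw}(1), the second becomes an admissible choice of $\beta_i$, up to a non-zero scalar. Morita's class therefore pulls back to a non-zero multiple of the corresponding class $d_i\in H^{4i-3}(\cK)$. For $i\ge2$ this is non-trivial in large genus by Theorem \ref{thmA}, and the case $i=1$ is due to Morita. This solves Problem \ref{prob}.
\end{proof}

\end{document}
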